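\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{fact}[lem]{Fact}
\newtheorem{assump}[lem]{Assumption}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{definition}
\newtheorem{ques}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hm}{\mathcal{H}}
\newcommand{\ms}{\mathbf{M}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ep}{\epsilon}
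\newcommand{\ls}{\lesssim}
\newcommand{\rpt}{\mathbb{RP}^2}
\newcommand{\rest}{\mathbin{\llcorner}}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lie}{Lie}

\title[The generic singular set mod 2]{Mod 2 area-minimizing submanifolds are generically smooth outside codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that in a generic smooth Riemannian metric, every $d$-dimensional area-minimizing mod $2$ current has a singular set of Hausdorff dimension at most $d-3$. This holds for all $d\ge3$ and all codimensions, and it improves Federer's bound $d-2$. We also prove that in codimension at least $2$ the dimension $d-3$ occurs on an open set of metrics in every non-zero homology class. This removes the hypothesis of a smooth representative from a theorem of Liu, and shows that his lower bound is optimal.
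\end{abstract}
\maketitle

\section{Introduction}
Every mod $2$ homology class of a closed Riemannian manifold contains a cycle of least area \cite{Fl}. We write $d$ for its dimension and $c$ for its codimension. The cycle need not be smooth, but Federer \cite{Fe2} and Simon \cite{Si2} proved the following.
\begin{quote}
\emph{The singular set of an area-minimizing mod $2$ current has Hausdorff dimension at most $d-2$ and is countably $(d-2)$-rectifiable.}
\end{quote}
Two $d$-planes that meet orthogonally along a $(d-2)$-plane show that the bound is attained \cite{Mo2}.

Yau and White asked whether singularities survive perturbations of the metric; see \cite{L1} for the history. They do not when $d=2$ \cite{W1}, or for integral hypersurfaces of low dimension \cite{CMS}. In the other direction, Liu \cite{L1}, improving on \cite{L2}, proved the following.
\begin{quote}
\emph{Let $d\ge3$ and $c\ge2$. If a non-zero mod $2$ class has a smoothly embedded representative, then on an open set of metrics all its minimizers have singular sets of dimension at least $d-3$.}
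\end{quote}
For an arbitrary non-zero class he obtains a non-empty singular set. Carlotto, Li and Wang \cite{CLW} have since found persistent isolated singularities of stationary varifolds. These works leave the following question open.
\begin{ques}
What is the largest dimension of a singular set that survives generic perturbations of the metric?
\end{ques}
The answer lies between $d-3$ and $d-2$. To our knowledge, Federer's bound had not been improved in generic metrics for any $d\ge3$, $c\ge2$. We show that the answer is $d-3$ throughout this range.

Let $M$ be a closed smooth manifold of dimension $d+c$. The space of metrics on $M$ carries the $C^\infty$ topology.
\begin{thm}\label{thmup}
Let $d\ge3$. There is a residual set of smooth metrics on $M$ for which every $d$-dimensional mod $2$ current $T$ that is locally area-minimizing in an open subset of $M$ satisfies
\[\dim_{\hm}\sing T\le d-3.\]
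\end{thm}
\begin{thm}\label{thmlow}
Let $d\ge3$, $c\ge2$, and let $[\Sigma]\in H_d(M,\Z/2\Z)$ be any non-zero class. There is a non-empty open set $\Omega_{[\Sigma]}$ of metrics for which every area-minimizing $T\in[\Sigma]$ satisfies $\hm^{d-3}(\sing T)>0$.
\end{thm}
\begin{cor}
For a generic metric in $\Omega_{[\Sigma]}$, every area-minimizing $T\in[\Sigma]$ has $\dim_{\hm}\sing T=d-3$.
\end{cor}

\subsection{Plan of our proof}
Outside a set of dimension $d-3$, a singular point has a tangent cone made of planes that meet orthogonally along a $(d-2)$-dimensional axis. For $d=2$, White \cite{W1} removes such points by changing the angle. For $d\ge3$ there is a new difficulty. The planes can be joined by necks $z_1z_2=\ep(y)$ or $\bar z_1z_2=\ep(y)$, whose size varies along the axis and may vanish on a complicated set. These are the gaps in Simon's decay lemma \cite{Si2}.

Call a set \emph{thick} if its dimension exceeds $d-3$. The proof of Theorem \ref{thmup} has three parts.
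\begin{enumerate}
\item At most points of a thick singular set, $T$ converges to its tangent cone at a power rate. Hence the orthogonality of the planes passes to blow-up limits.
\item After normalization, the neck sizes converge to an energy-minimizing map into a union of linear subspaces. Such a map cannot vanish on a thick set unless it is zero. So at scales where the singular set is thick, $T$ is approximated to high order by smooth sheets that meet orthogonally.
\item A small Weierstrass-type perturbation of the metric makes such an approximation impossible. A Baire argument finishes the proof.
\end{enumerate}

Several ingredients are borrowed. Comparing area with coordinate projections is Morgan's idea \cite{Mo1,Mo2}. Sections \ref{secen} and \ref{sectan} adapt estimates of Simon \cite{Si2,Si3} to curved metrics, with errors quadratic in the excess, and use a covering in the style of Naber and Valtorta \cite{NV}. The analysis of the limit map follows Almgren's frequency method, as in \cite{GS,CL}. Theorem \ref{thmlow} uses Liu's cycle \cite{L1}, the non-bounding link argument of \cite{HP,L1}, and Zhang's way of confining minimizers \cite{Zh}. It does not need the Veronese cone to be minimizing.

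\subsection{Overview of the paper}
Section \ref{secdef} fixes notation and Section \ref{secen} proves energy estimates. Part (1) is Section \ref{sectan}. Part (2) occupies Sections \ref{secneck} and \ref{secblow}. Section \ref{secup} contains part (3) and the proof of Theorem \ref{thmup}. Section \ref{seclow} proves Theorem \ref{thmlow} and can be read independently. Section \ref{secdis} lists what remains open.

\section{Basic definitions}\label{secdef}
\subsection{Mod 2 currents}
We identify a rectifiable mod $2$ current with its underlying set \cite{Fe1,Fl}. In coordinates, the mass $\ms$ and the integrals $\int_T$ are Euclidean unless a metric is indicated. We write $\hm^s_\infty$ for Hausdorff content. The notation $A\ls B$ means $A\le CB$, where $C$ depends only on the dimensions and on parameters already fixed. We use the monotonicity formula, the constancy theorem and the following facts.

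\begin{fact}[\cite{Al,Si1,W2}]\label{fctcpt}
Minimizing mod $2$ currents of bounded mass, for metrics converging in $C^2$, subconverge to a minimizing current, as currents, as varifolds and in support. Near a regular point of the limit they are single graphs and converge in $C^{1,\alpha}$.
\end{fact}
\begin{fact}[\cite{Fe2,Mo1,W3}]\label{fctcone}
A two-dimensional minimizing mod $2$ current has isolated singularities, and if it is a cone it is a union of mutually orthogonal planes. Outside a set of dimension at most $d-3$, each singular point of a $d$-dimensional minimizer has a tangent cone that is the product of $\R^{d-2}$ with at least two such planes.
\end{fact}
\begin{fact}[\cite{Si4}]\label{fctabs}
For $\theta\in(0,1)$ there is $\eta>0$ with this property. If a finite measure satisfies $\mu(B_{\theta r}(p))\le\eta\mu(B_r(p))+\Gamma r^{-2}$ for all $B_r(p)\subset B_7$, then $\mu(B_6)\ls\Gamma$.
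\end{fact}

\subsection{The model cone}
Put $m=d-2$ and fix $Q\ge2$ with $2Q\le c+2$. Write points of $\R^{d+c}$ as $p=(y,x)$, where
\[y\in\R^m,\qquad x=(z_1,\dots,z_Q,z_0)\in\C_1\times\dots\times\C_Q\times\R^{c+2-2Q}.\]
Let $Y=\{x=0\}$, $P_i=\R^m\times\C_i$ and $\CC=\sum P_i$. Let $\pi_i$ be the orthogonal projection to $P_i$, and put $u_i=p-\pi_ip$ and $u=\min_i|u_i|$. The slice of $T$ over $y$ is $T_y$.

Let $\Omega_i$ be the volume form of $P_i$. For a $d$-plane $\xi$, with $e_1,\dots,e_m$ the standard basis of $Y$, set
\[J_i=|\Omega_i(\xi)|,\quad \DD=1-\sum_iJ_i,\quad \Upsilon^2=\sum_a|e_a^\perp|^2,\quad t=\min_i\Big(\frac{|u_i|}{|x|}+|\xi-P_i|\Big).\]
For signs $\sigma=(\sigma_i)$, Wirtinger's inequality gives $\sum\sigma_i\Omega_i\le1$. Equality holds on the set $\FF_\sigma$ of planes $\R^m\times\ell$, where $\ell$ is a complex line in $\C^Q$ for the complex structure that $\sigma$ determines. The maximum is non-degenerate transversally to $\FF_\sigma$. Hence $\DD\simeq\dist(\xi,\bigcup\FF_\sigma)^2$, and
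\begin{equation}\label{eqpt}
\Upsilon^2\ls\DD\ls t^2,\qquad |x^\perp|^2+|u_i|^2J_i\ls|x|^2t^2.
\end{equation}

For a current $S$, choose a Borel set $G_i\subset S$ that contains one point nearest to $P_i$ from each non-empty finite fiber of $\pi_i|_S$. The \emph{energy} of $S$ is the measure
\[\mu_S=\Big(1-\sum_iJ_i1_{G_i}\Big)\hm^d\rest S\ \ge\ \DD\,\hm^d\rest S.\]
Since $\pi_i$ is injective on $G_i$, for any function $\varrho(y)$ and any $k\ge0$ we have
\begin{equation}\label{eqtube}
\int_{S\cap\{|x|\le\varrho(y)\}}|x|^k\le\int\varrho^k\,d\mu_S+C\int\varrho^{k+2}\,dy.
\end{equation}

\subsection{The defect of a metric}
Let $g_E$ be the Euclidean metric.
\begin{defn}
A symmetric tensor $g$ is \emph{normal} if along $Y$ we have $g_{xy}=0$, the block $g_{xx}$ is a multiple of the identity, and $\partial_xg_{z_iz_j}=0$ for $0\le i<j\le Q$. The \emph{defect} $\fd(g)$ of a metric consists of $g_{xy}$, the trace-free part of $g_{xx}$ and the $\partial_xg_{z_iz_j}$ along $Y$, together with the $g$-mean curvatures $H_i$ of the planes $P_i$.
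\end{defn}
\begin{assump}\label{ass}
The current $T$ is $g$-minimizing in $B_8$, and its mass ratios in $B_1$ and $B_8$ are within $\frac12$ of $Q$. We put $\delta=\|g-g_E\|_{C^{14}}$ and $\fa=\|\fd(g)\|_{C^{10}}$. The \emph{excess} $\ee$ is a positive number with
\[\ee\ge\|u\|_{L^2(T\cap B_8)}+\fa.\]
Both $\delta$ and $\ee$ are at most a small constant $\delta_0$.
\end{assump}
Note that $\fa\ls\delta$. Extending the first components of $\fd(g)$ polynomially in $x$, we can write $g$ as a normal metric plus a tensor of $C^{10}$ norm $O(\fa)$. Assumption \ref{ass} is in force in Sections \ref{secen}--\ref{secblow}.

\section{Energy estimates}\label{secen}
\begin{lem}\label{lemgraph}
In $B_7\cap\{|x|\ge C\ee^{2/(d+2)}\}$, the current $T$ consists of one graph of small slope over each $P_i$. On $\{|x|\ge r\}$ these graphs have $C^4$ norm at most $C(r)\ee$. Moreover
\[\int_{T\cap B_7}|x|^2t^2\ls\ee^2,\qquad\int_{T\cap B_7}t^2\ls\ee.\]
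\end{lem}
\begin{proof}
By Fact \ref{fctcpt}, $T$ is close to $\CC$. Consider a ball of radius comparable to $|x|$ that avoids $Y$. Either the mean of $u^2$ on it is $\gtrsim|x|^2$, or in a smaller concentric ball $T$ is empty or a single graph. In the second case Schauder estimates bound $|x|^2t^2$ by the mean of $u^2$ plus $\fa^2|x|^4$. In the first case this bound is trivial. The first case does not occur for $|x|\ge C\ee^{2/(d+2)}$, so the graphs continue inward to that radius. Summing over a Whitney cover gives the first integral bound. For the second, note that $T\cap\{|x|\le\sqrt\ee\}$ has mass $O(\ee)$.
\end{proof}

We will need errors of order $\ee^2$. A neck of radius $\rho$ can have $\ee^2\approx\rho^4|\log\rho|$ but $\int t^2\approx\rho^2$, so Taylor expansion alone is not enough.

Let $\Phi(p,\xi)$ be a $C^6$ integrand that vanishes outside $B_2$, and put $\Phi(S)=\int_S\Phi(p,T_pS)$. For graphs $w$ over $P_i$, expand its Lagrangian to first order as $\ell_i+a_i\cdot w+\sum_ab_i^a\cdot\partial_aw$. Put $h_i=a_i-\sum_a\partial_ab_i^a$.
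\begin{defn}
The integrand $\Phi$ is \emph{admissible} if
\begin{enumerate}
\item for each $\sigma$, the function $\Phi-\sum_i\sigma_i\Phi(p,P_i)\Omega_i$ and its first derivatives vanish on $Y\times\FF_\sigma$;
\item $b_i^a=O(|z_i|^2)$ when $a$ is a $z_i$-direction.
\end{enumerate}
\end{defn}
Condition (1) implies that all $b_i^a$ vanish on $Y$. Admissibility is preserved under sums, multiplication by functions of $p$, and differentiation in a parameter.

The area integrand $\Phi_g$ of a normal metric satisfies (1) and (2). Condition (2) is immediate. For (1), the off-diagonal blocks of $g$ do not affect the $1$-jet along $Y\times\FF_\sigma$. For a block diagonal metric, the function in (1) is non-negative by Wirtinger's inequality, and it vanishes on $Y\times\FF_\sigma$.

\begin{lem}\label{lemint}
Let $S$ be a cycle in $B_7$ that agrees with $T$ on $\{|x|\ge\frac1{10}\}$. Put $E(S)=\ee^2+\mu_S(B_4)+\int_{S\cap B_4}|x|^2t^2$. Then
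\[\Big|\Phi(S)-\Phi(\CC)-\sum_i\int_{S\cap B_4}h_i(\pi_ip)\cdot u_i\,J_i\Big|\ls\|\Phi\|_{C^6}\Big(E(S)+\int_{S\cap B_4}t^2\Big).\]
If $\Phi$ is admissible, the last integral can be omitted.
\end{lem}
\begin{proof}
Normalize $\|\Phi\|_{C^6}=1$. Let $\zeta_i$ be a $0$-homogeneous cutoff in $x$ that is $1$ for $|u_i|\le|z_i|/20$ and $0$ for $|u_i|\ge|z_i|/10$. Put $f_i^a=\zeta_i\,b_i^a\cdot u_i$ and
\[\beta_i=(\ell_i+h_i\cdot u_i)\,\Omega_i+\sum_adf_i^a\wedge\iota_a\Omega_i.\]

\emph{Step 1.} We claim that $|\Phi-\sum_i\sgn(\Omega_i)\beta_i|\ls t^2$, and that the bound is $|x|^2t^2+\DD$ if $\Phi$ is admissible.

Suppose $t$ is small and its minimum is attained at $i$. Then $\beta_i$ is the first-order Taylor polynomial of $\Phi$ along $P_i$, and $\beta_j=O(t^2)$ for $j\ne i$. This gives the general bound, which is trivial when $t\gtrsim1$.

Now let $\Phi$ be admissible and $t$ small. Take $\sigma_j=\sgn\Omega_j(\xi)$, and let $R=\Phi-\sum\sigma_j\beta_j$ with $\zeta_i$ replaced by $1$ and the other $\zeta_j$ by $0$. Use coordinates $(y,z_i,\theta,n)$, where $\theta$ parametrizes $\FF_\sigma$ near $P_i$, and $n$ consists of $u_i$ and the coordinates normal to $\FF_\sigma$. Then $R$ and $dR$ vanish on $\{\theta=n=0\}$. By admissibility they also vanish on $\{z_i=n=0\}$. Hence
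\[|R|\ls(|z_i||\theta|+|n|)^2\ls|x|^2t^2+\DD.\]

If instead $t\gtrsim1$, use condition (1) and the bound $|df_i^a\wedge\iota_a\Omega_i|\ls|x|^2+|x|\sqrt\DD$. For $z_i$-directions this bound follows from (2). For $y$-directions it holds because a form with three $dx$ factors vanishes on $\FF_\sigma$.

\emph{Step 2.} The boundary of $S\rest B_4$ projects into $P_i\cap B_2$ only within distance $C\ee$ of $Y$. By the constancy theorem, $\pi_i(S\cap B_4)$ covers $P_i\cap B_2$ outside a set of measure $O(\ee^2)$. Multiple coverings are counted by $\mu_S$. Therefore $\int_S\ell_iJ_i=\int_{P_i}\ell_i+O(E(S))$.

\emph{Step 3.} Let $f\ge0$ be Lipschitz with compact support in $B_4$. In the upper half of $P_i\times\R$, the current $(\pi_i,f)_\#S$ is a cycle of codimension one. So it bounds a bounded set of finite perimeter. The horizontal components of the outer normal of this set integrate to zero. At almost every point of $S$ that is alone in its $\pi_i$-fiber and has $J_i>0$, the set lies below the image point. Hence
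\[\Big|\int_S\sgn(\Omega_i)\,df\wedge\iota_a\Omega_i\Big|\le2\int_{\mathcal M}|df\wedge\iota_a\Omega_i|,\]
where $\mathcal M$ is the set of all other points of $S\cap B_4$. Note that $\int_{\mathcal M}J_i\le2\mu_S(B_4)$.

Apply this to the positive and negative parts of $f_i^a$. Where $t$ is small, the integrand on the right is $\ls t\ls t^2+J_i$ in general, and $\ls|x|t\ls|x|^2t^2+J_i$ in the admissible case. Where $t\gtrsim1$, it was bounded in Step 1. The three steps together prove the lemma.
\end{proof}

Let $\mathbf V(X)=\int_T\dv_TX$ be the Euclidean first variation. Call a field \emph{symmetric} if it has the form $X=(X_0,\lambda x)$, where $X_0$ and $\lambda$ are smooth functions of $(y,|x|^2)$.

We record one identity. Let $\psi\ge0$ be a smooth function of $(y,|x|^2)$ supported in $B_{5/4}$. Choose $\psi_1=\chi_1(|x|)\int_0^\infty\psi\,s\,ds$, where $s=|x|$ and $\chi_1\ge0$ is supported in $(\frac54,\frac32)$ with $\int\chi_1s\,ds=1$. Then $\lambda=s^{-2}\int_0^s(\psi-\psi_1)s\,ds$ is non-negative and supported in $B_2$. We have
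\[\dv_\xi(\lambda x)=\psi-\psi_1+\lambda\Upsilon^2-x^\perp\cdot\nabla\lambda,\]
and therefore
\begin{equation}\label{eqscale}
\int_T(\psi-\psi_1)\le\mathbf V(\lambda x)+C\int_{T\cap B_2}\big(|x^\perp|^2+|x^\perp|\Upsilon\big).
\end{equation}

\begin{lem}\label{lemen}
Put $\varkappa=\delta\ee+\fa$, and let $X$ be supported in $B_2$. Then
\begin{enumerate}
\item[(a)] $\mu_T(B_6)\ls\ee^2$;
\item[(b)] $|\mathbf V(X)|\ls\varkappa\|X\|_{C^8}$;
\item[(c)] $|\mathbf V(X)|\ls\varkappa\ee\|X\|_{C^8}$ if $X$ is symmetric.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\|X\|_{C^8}=1$, and let $\Phi$ be the derivative of $\Phi_g-\Phi_{g_E}$ along the flow of $X$. Then $\|\Phi\|_{C^6}\ls\delta$, $\Phi(T)=-\mathbf V(X)$ and $|\Phi(\CC)|\ls\fa$.

Suppose $X$ is symmetric. It is tangent to each $P_i$, so $\Phi(\CC)=0$ and $|h_i|\ls\fa$. Also $\Lie_X$ preserves normal tensors. So $\Phi$ is an admissible integrand of norm $O(\delta)$ plus an integrand of norm $O(\fa)$. Lemmas \ref{lemgraph} and \ref{lemint} give
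\begin{equation}\label{eqpre}
|\mathbf V(X)|\ls\delta E(T)+\fa\ee.
\end{equation}

In \eqref{eqscale} take $\psi=1$ on $B_1$. Since $\psi(p)=\psi(\pi_ip)+O(|u_i|^2)$, Step 2 above gives $\int_T\psi\ge\int_{\CC}\psi+\mu_T(B_1)-C\ee^2$. Lemma \ref{lemgraph} gives $\int_T\psi_1\le\int_{\CC}\psi+C\ee^2$. With \eqref{eqpt} and \eqref{eqpre} we obtain $\mu_T(B_1)\le\eta\mu_T(B_4)+C_\eta\ee^2$, for any given $\eta$ if $\delta_0$ is small.

Now take any $B_r(p)\subset B_7$. We claim that $\mu_T(B_{r/80}(p))\le\eta\mu_T(B_r(p))+Cr^{-2}\ee^2$. This is trivial if $r\ls\ee^{2/(d+2)}$. For larger $r$, if $|x(p)|\le r/40$, it is the last estimate rescaled. If $|x(p)|>r/40$, then $T$ is a graph on $B_{r/80}(p)$ and $\mu_T\ls t^2\hm^d$ there, so Lemma \ref{lemgraph} applies.

Fact \ref{fctabs} now gives (a). Then \eqref{eqpre} gives (c), and the general case of Lemma \ref{lemint} gives (b).
\end{proof}

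\section{Tangent cones at most singular points}\label{sectan}
Let $Z$ be the set of points of $B_{1/2}$ at which $T$ has a tangent cone congruent to $\CC$. The \emph{coordinates of $p$} are affine coordinates centered at $p$ in which $g(p)=g_E$. Let $T_{p,r}$ be $T$ in these coordinates, dilated by $1/r$.

\begin{prop}\label{proptan}
Let $s>m-1$ and let $\delta_0=\delta_0(s)$ be small.
\begin{enumerate}
\item[(a)] For $p\in Z$ and $r\le1$ we have $|x(p)|\ls\ee$ and
\[\int_{T\cap B_r(p)}\dist(\cdot,p+\CC)^2\ls r^{d+7/4}\ee^2.\]
\item[(b)] For each $\eta>0$ there are $\alpha,\Lambda>0$, depending only on $s,\eta,d,c$, and a set $Z'\subset Z$ with $\hm^s_\infty(Z\setminus Z')\le\eta$, such that the following holds. At each $p\in Z'$ the tangent cone $\CC_p$ is unique and lies within $\Lambda\ee$ of $\CC$. For $r\le\frac12$ and $\varphi\in C_c^\infty(B_1)$,
\[\Big|\int_{T_{p,r}}\varphi-\int_{\CC_p}\varphi\Big|\le\Lambda r^\alpha\ee\|\varphi\|_{C^8}.\]
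\end{enumerate}
\end{prop}

\subsection{Proof of (a)}
Put $\ee_0=\ee+|x(p)|$, which is small by Lemma \ref{lemgraph}. Obtain the coordinates $q$ of $p$ from a translation, a block diagonal map that is scalar in $x$, and a map $I+O(\ee_0)$. In them the defect is $O(\ee_0)$, and its components of order zero vanish at the origin. So for $T_{p,r}$ with $r\le\frac12$ we have
\[\delta_r\ls r\delta,\qquad\fa_r\ls r\ee_0,\qquad\ee_r=h(r)+\fa_r,\qquad h(r)=\|u\|_{L^2(T_{p,r}\cap B_8)}.\]
The mass ratios are close to $Q$ by monotonicity. Lemma \ref{lemen}(b),(c) holds at every scale, because when $\ee_r$ is not small it follows from $|\mathbf V(X)|\ls\delta_r\|X\|_{C^1}$.

Fix a non-increasing function $\psi(|q|^2)$ supported in $B_{5/4}$, with $\psi'<0$ on $\overline{B_1}$ and $\int_{P_1}\psi=1$. Put
\[\vartheta(p,r)=\int_{T_{p,r}}\psi,\qquad\mathcal R(r)=\int_{T_{p,r}\cap B_1}|q^\perp|^2.\]
The field $\psi q$ is symmetric, so
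\begin{equation}\label{eqmon}
r\partial_r\vartheta\ge C^{-1}\mathcal R(r)-Cr(\delta\ee_r+\ee_0)\ee_r.
\end{equation}
We have $\vartheta(p,0+)=Q$, and $|\vartheta(p,\frac12)-Q|\ls\ee_0^2$ by Lemma \ref{lemint}. The integral $\mathcal I=\int_0^{1/2}\mathcal R\,dr/r$ is finite by monotonicity, and \eqref{eqmon} gives
\[\mathcal I\ls\ee_0^2+\int_0^{1/2}(\delta h^2+\ee_0h)\,dr.\]

Let $\tilde u\simeq u$ be $1$-homogeneous in $x$, with $\tilde u^2\in C^1$. Put $\varphi=\tilde u^2|q|^{-d-7/4}$. The $g$-divergence of $\varphi q$ along $T$ is
\[\big(\tfrac14+O(\delta)\big)\varphi+O\big(\tilde u|q^\perp||q|^{-d-7/4}\big).\]
Stationarity, a cutoff and the Cauchy--Schwarz inequality give $\int_0^{1/2}r^{1/4}h^2\,dr/r\ls\ee_0^2+\mathcal I$. Combining the two bounds, $\mathcal I\ls\ee_0^2$ and $h(r)^2\ls r^{-1/4}\ee_0^2$.

It remains to bound $x(p)$. Fix a small $r$. In $B_r(p)$, most of $T$ is graphical over $\CC$, and $\sum_i|u_i(p)|^2\ge|x(p)|^2$ because $Q\ge2$. Hence
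\[|x(p)|^2\ls r^{-d}\int_{T\cap B_r(p)}\big(u^2+\dist(\cdot,p+\CC)^2\big)\le C(r)\ee^2+Cr^{7/4}\ee_0^2.\]
Absorbing the last term proves (a).\qed

\subsection{Proof of (b)}
From now on we take $\ee_r=Cr^{-1/8}\ee$, so that $\varkappa_r\ls r^{7/8}\ee$. By \eqref{eqmon}, for a large constant $C_0$ the function
\[\GG(p,r)=\vartheta(p,r)-Q+C_0r^{1/2}\ee^2\]
satisfies $0\le\GG\ls\ee^2$ and $r\partial_r\GG\gtrsim\mathcal R(r)+r^{1/2}\ee^2$.

\begin{lem}\label{lemsplit}
Let $\theta>0$, $r\le\frac1{80}$, and let $\delta_0=\delta_0(\theta)$ be small. Suppose $p_0,\dots,p_m\in Z$ are within distance $r$ of each other, and each is at distance at least $\theta r$ from the affine span of the preceding ones. Then
\[\GG(p_0,r)\le C_\theta\sum_j\big(\GG(p_j,40r)-\GG(p_j,20r)\big).\]
\end{lem}
\begin{proof}
Work with $T_{p_0,r}$. Let $Y'$ be the span of the $p_j$, and define $y',x',\Upsilon'$ using $Y'$. The vector $x'$ and a basis of $Y'$ are bounded linear combinations of the vectors $q-p_j$. So the right side of the lemma controls
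\[\mathcal B=\int_{T_{p_0,r}\cap B_{10}}\big(|x'^\perp|^2+\Upsilon'^2\big)+r^{1/2}\ee^2,\]
which is small. It suffices to prove $\vartheta(p_0,r)-Q\ls\mathcal B$.

By (a), applied at scale comparable to $r$, a rotation of size $O(\ee_r)$ takes $Y$ to $Y'$. This is trivial if $\ee_r$ is not small. Lemma \ref{lemen}(b),(c) then gives $|\mathbf V(\lambda x')|\ls\varkappa_r\ee_r\ls\mathcal B$. By \eqref{eqscale} for the axis $Y'$, we are left to prove $\int\psi_1\le Q+C\mathcal B$.

By Facts \ref{fctcpt} and \ref{fctcone}, $T_{p_0,r}$ is close to a union of $Q$ planes through $Y'$. Over the region $\{|y'|<2,\ 1<|z|<2\}$ of each plane it is a smooth graph $w$ of small slope. Its Euclidean mean curvature there is $O(\varkappa_r)$. This follows from Schauder estimates if $\ee_r$ is small, and from $\delta_r\ls\varkappa_r$ otherwise. Rotate each plane about $Y'$ so that $w$ is $L^2$-orthogonal to the linear functions of $z$. For such $w$,
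\[\|w\|_{H^1}\ls\|\nabla_{y'}w\|_{L^2}+\|w-z\cdot\nabla_zw\|_{L^2}+\|\Delta w\|_{H^{-1}}.\]
Indeed, the right side together with $\|w\|_{L^2}$ controls all first derivatives of the angular derivative of $w$ in $H^{-1}$. It therefore controls that derivative in $L^2$, by Ne\v cas's inequality. Compactness removes $\|w\|_{L^2}$, since the right side vanishes only on linear functions of $z$.

The first two terms are $O(\sqrt{\mathcal B})$. The third is at most $C\varkappa_r$ plus a small multiple of $\|w\|_{H^1}$. So $\|w\|_{H^1}^2\ls\mathcal B$. The integral of $\psi_1$ over each graph is $1+O(\|w\|_{H^1}^2)$, which finishes the proof.
\end{proof}

Fix a small $\theta$. Let $F\subset Z$ have diameter at most $r$, and let $\GG_F=\sup_F\GG(\cdot,40r)$. By Lemma \ref{lemsplit} there is $c_\theta>0$ such that the points of $F$ with $\GG(p,40\theta r)>(1-c_\theta)\GG_F$ lie within $\theta r$ of an $(m-1)$-plane. Divide these points into $C\theta^{1-m}$ sets of diameter at most $\theta r$. Divide the other points into $C\theta^{-d-c}$ such sets, and say that these sets have \emph{dropped}.

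Iterate this, and give a set of generation $n$ with $k$ drops in its ancestry the weight $\theta^{ns+k(d+c)}$. In each generation the total weight is multiplied by at most $C\theta^{s-m+1}\le\theta^{2a}$, where $a=(s-m+1)/4$. So the sets of generation $n$ with $k\le an/(d+c)$ have total $s$-content $O(\theta^{an})$. Remove them for all $n\ge n_0(\eta)$, and let $Z'$ be what remains. For $p\in Z'$ we get $\mathcal R(r)\ls\GG(p,2r)\le C_\eta r^{2\alpha}\ee^2$, with some $\alpha\in(0,\frac14]$.

Finally, by Lemma \ref{lemen}(b),
\[\Big|r\partial_r\int_{T_{p,r}}\varphi\Big|=\Big|\mathbf V(\varphi q)+\int_{T_{p,r}}\nabla\varphi\cdot q^\perp\Big|\ls\big(\varkappa_r+\sqrt{\mathcal R(r)}\big)\|\varphi\|_{C^8}.\]
Integration gives the rate and the uniqueness of the tangent cone. Comparing with Lemma \ref{lemint} at $r=\frac12$ shows that $\CC_p$ is within $\Lambda\ee$ of $\CC$.\qed

\section{Necks}\label{secneck}
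\begin{defn}
For $\alpha=(i,j,\pm)$ with $1\le i<j\le Q$, put $f_\alpha=z_iz_j$ or $f_\alpha=\bar z_iz_j$ according to the sign. Two distinct labels \emph{conflict} if they share an index. Let $\XX$ be the set of complex vectors $\ep=(\ep_\alpha)$ with $\ep_\alpha\ep_\beta=0$ whenever $\alpha$ and $\beta$ conflict. For $\ep\in\XX$, the surface $N_\ep$ is the union of the necks $\{f_\alpha=\ep_\alpha\}\subset\C_i\times\C_j$ with $\ep_\alpha\ne0$, and of the planes $\C_k$ for the unused indices $k$.
\end{defn}
The formula $\mathcal P(\ep)_\alpha=\frac{\ep_\alpha}{|\ep_\alpha|}\big(|\ep_\alpha|-\max_\beta|\ep_\beta|\big)_+$, where $\beta$ ranges over the labels in conflict with $\alpha$, defines a Lipschitz retraction onto $\XX$.

Fix a small $\tau>0$. For $y\in B_2^m$ and $r\le1$ put
\[\omega(y,r)^2=\ee^2+r^{-m}\int_{T\cap B_{4r}(y,0)}(\DD+u^2).\]
Let $r_0(y)$ be the least $s$ such that $\omega(y,r)\le s^{1+\tau}r^{-\tau}$ for all $r\in[s,1]$. The definition gives $r_0(y')\ls r_0(y)+|y-y'|$. We may therefore replace $r_0$ by a larger, comparable, Lipschitz function. Put $\fm=r_0^{1+\tau}$.

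By the minimality in the definition, there is $r\gtrsim r_0$ with $\omega(y,r)\gtrsim\fm r^{-\tau}$. Lemma \ref{lemen}(a) gives $\int\omega(y,r)^2dy\ls\ee^2$ and $\omega\ls r^{-m/2}\ee$. Summing over dyadic $r$, we obtain
\begin{equation}\label{eqm}
\ee\le\fm,\qquad\int\fm^2\,dy\ls\ee^2,\qquad r_0\ls\ee^{2/(m+2)}.
\end{equation}

\begin{prop}\label{propneck}
There are $\Lambda$ and $\delta_0$, depending on $\tau$, such that for each $y\in B_2^m$ there is $\ep(y)\in\XX$ with the following property. In $\{\Lambda r_0\le|x|\le1\}$, the slice $T_y$ consists of regular points of $T$ and is a normal graph $v$ of small slope over $N_{\ep(y)}$, with
\[|v|+|x||\nabla v|+|x|\Upsilon\ls\fm|x|^{-\tau}.\]
\end{prop}

We need two lemmas.
\begin{lem}\label{lemslice}
Let $p=(y,x)\in T$ with $r=|x|\in[r_0(y),1]$. Suppose that in a ball about $p$ of radius comparable to $r$, the current $T$ is a graph over a plane containing $Y$, with bounded scale-invariant $C^3$ norm. Then at $p$ we have $r\Upsilon+r^2|H_{T_y}|\ls\fm r^{-\tau}$, where $H_{T_y}$ is the Euclidean mean curvature of the slice.
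\end{lem}
\begin{proof}
Write $\omega=\omega(y,r)$. Let $g_*$ be the normal part of $g$, frozen at $(y,0)$. Near $p$ we have $|g-g_*|\ls r+\fa\ls r$. Let $\mathcal M$ be the minimal surface operator of $g_*$, and let $w$ be the graph function. We claim that $r^2|\mathcal Mw|+r^3|\nabla\mathcal Mw|\ls\omega$.

If $u/r$ is not small on average, then $\omega\gtrsim r^2$, and the claim follows from $g$-minimality. Otherwise take $w$ to be the graph over some $P_i$. Schauder estimates bound its scale-invariant $C^4$ norm by $C\omega/r^2$. Also $\mathcal Mw=O(\fa+r|\nabla^2w|+|\nabla w|+|w|)$, and the corresponding bound holds for its derivative. The claim follows.

Differentiating in $y$, we find that $\nabla_yw$ solves a linear elliptic system with right side $O(\omega/r^3)$. By \eqref{eqpt}, its mean square is $O(\omega^2/r^2)$. Hence $r|\nabla_yw|+r^2|\nabla\nabla_yw|\ls\omega$. Every term by which $\mathcal M$ differs from the operator of the slice contains $\nabla_yw$ or its derivative.
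\end{proof}

\begin{lem}\label{lemweight}
Let $N$ be a planar annulus $\{\rho\le|z|\le1\}$, or the part $\{|x|\le1\}$ of a neck. Let $v$ be a normal field on $N$ with sufficiently small scale-invariant $C^2$ norm, whose graph has $|H|\le\fm|x|^{-2-\tau}$. In the neck case assume that $v$ vanishes at a point of the waist. Then
\[\sup_N|x|^\tau(|v|+|x||\nabla v|)\ls\fm+\mathfrak b,\]
where $\mathfrak b$ is the same supremum over the dyadic annuli at the boundary of $N$.
\end{lem}
\begin{proof}
If not, take a sequence of counterexamples with $C^2$ norms tending to zero. Rescale at a point where the supremum is attained, and normalize. By $W^{2,p}$ estimates we get a non-zero Jacobi field $v$ with $|v|+|x||\nabla v|\le|x|^{-\tau}$.

If the limit surface has boundary, then $v$ vanishes on an open set, so $v=0$. If the limit is $\C\setminus\{0\}$, then $v$ is harmonic, and its Fourier series shows that $v=0$.

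Otherwise the limit is a whole neck. The components of $v$ normal to $\C_i\times\C_j$ are harmonic and decay, so they vanish. On a holomorphic curve the second variation is a multiple of $\int|\bar\partial v|^2$ \cite{Ss}. The decay lets us integrate by parts, so the remaining component is holomorphic. Then $df_\alpha(v)$ is a holomorphic function with sublinear growth at both ends. It is constant, and it vanishes at a point of the waist. So again $v=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propneck}]
Consider any sequence of currents and points $y$ with $\delta,\ee\to0$. It suffices to prove the conclusion along a subsequence, with some finite constants.

Call a scale $r$ \emph{$i$-flat} if in $\{|y'-y|<r,\ r/2<|z_i|<2r,\ |u_i|<r/10\}$ the current $T$ is a single graph over $P_i$ with scale-invariant $C^3$ norm at most $\eta$. Here $\eta$ is much smaller than the constant required in Lemma \ref{lemweight}. Let $\rho_i\ge r_0$ be the least radius such that all scales in $[\rho_i,1]$ are $i$-flat. Then $\rho_i\to0$. By Lemmas \ref{lemslice} and \ref{lemweight}, the $i$-th sheet of $T_y$ satisfies
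\begin{equation}\label{eqdecay}
|u_i|+|z_i||\nabla u_i|\ls\rho_i^{1+\tau}|z_i|^{-\tau}\qquad(\rho_i\le|z_i|\le1).
\end{equation}
We pass to subsequences so that all ratios of scales converge in $[0,\infty]$.

Let $r\to0$ with $r/r_0\to\infty$, and put $I(r)=\{i:\rho_i/r\text{ is bounded}\}$. We claim that the blow-up of $T$ at $(y,0)$ at scale $r$ is $\R^m\times N$, where
\begin{itemize}
\item $N$ is a union of components of some $N_\ep$, with ends indexed by $I(r)$;
\item $\C_i$ is a component of $N$ if and only if $\rho_i/r\to0$.
\end{itemize}
We argue by downward induction on $|I(r)|$.

The blow-up has density at most $|I(r)|$ at infinity. This is clear if $|I(r)|=Q$. Otherwise apply the claim at the scale $\min_{j\notin I(r)}\rho_j$. That blow-up has density $|I(r)|$ at the origin, and monotonicity gives the bound.

For each fixed $k$ we have $\omega(y,kr)=o(r)$. So the blow-up has $\DD=0$, and is a product $\R^m\times N$. By \eqref{eqdecay}, $N$ has an end decaying to $\C_i$ for each $i\in I(r)$. By the density bound it has no other ends.

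The singular points of $N$ are isolated. By analyticity, each component of its regular part has all its tangent planes in a single $\FF_\sigma$. So the component is a complex curve, and its normalization is a compact Riemann surface with the ends removed. If it contains the end $i$, then $z_i$ (or $\bar z_i$) is meromorphic, has a single simple pole, and vanishes at every other end. Hence there are at most two ends. With one end the component is $\C_i$. With two ends it lies in $\C_i\times\C_j$, and the appropriate $f_\alpha$ is bounded and so constant. It is therefore a neck.

If $\rho_i/r\to0$, then \eqref{eqdecay} shows that $\C_i$ is a component. Conversely, suppose that $\C_i$ is a component and $\rho_i\simeq r$. Then Fact \ref{fctcpt} makes the scales near $\rho_i$ $i$-flat, which contradicts the choice of $\rho_i$. This proves the claim.

The claim shows that the indices with $\rho_i/r_0\to\infty$ are grouped in pairs, and that each pair of sheets is joined by a neck at scale $\rho_i$. It also shows that, for some $\Lambda$, nothing else is present in $\{|x|\ge\Lambda r_0\}$. For the unpaired sheets, \eqref{eqdecay} is the required estimate.

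For a pair, let $\ep_\alpha$ be the value of $f_\alpha$ at a point of $T_y$ with $|z_i|=|z_j|$. We take the normal graph over $\{f_\alpha=\ep_\alpha\}$. At the corresponding waist point, $v$ has no component in $\C_i\times\C_j$. The proof of Lemma \ref{lemweight} uses only this much of its hypothesis. So $|v|+|x||\nabla v|\ls(\fm+|\ep_\alpha|)|x|^{-\tau}$. At a small fixed radius $r$, this gives
\[|\ep_\alpha|/r\le C(r)\ee+C(\fm+|\ep_\alpha|)r^{-\tau}.\]
Hence $|\ep_\alpha|\ls\fm$. The bound on $\Upsilon$ is in Lemma \ref{lemslice}.
\end{proof}

\section{The blow-up}\label{secblow}
Consider a sequence $(g_n,T_n,\ee_n)$ satisfying Assumption \ref{ass}, with $\delta_n,\ee_n\to0$. We pass to subsequences freely and usually omit $n$. Let $H_i^\infty=\lim H_i/\ee$. Let $Z_\infty\subset Y$ be the Hausdorff limit of the sets $Z_n$ of Section \ref{sectan}.

\begin{prop}\label{propblow}
\begin{enumerate}
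\item[(a)] The graph functions of $T$, divided by $\ee$, converge in $C^2$ away from $Y$ to functions $v_i$. These solve $\Delta v_i=-H_i^\infty$ on all of $P_i\cap B_4$.
\item[(b)] If $\dim_{\hm}Z_\infty>m-1$, then
\[\lim_{R\to0}\limsup_{n\to\infty}\ee^{-2}\int_{T\cap B_1\cap\{|x|\le R\}}u^2=0.\]
\end{enumerate}
\end{prop}

\subsection{Proof of (a)}
Lemma \ref{lemgraph} gives the convergence, the equation off $Y$, and $v_i\in L^2$. Write $v_i^j$ for the $z_j$-component of $v_i$. Expanding $\DD$ to second order and using Lemma \ref{lemen}(a), we find that $\nabla_yv_i$, $\nabla v_i^0$ and $\min(|\partial v_i^j|,|\bar\partial v_i^j|)$ lie in $L^2$.

The distribution $\Delta v_i+H_i^\infty$ lies in $H^{-2}$ and is supported on $Y$. It therefore involves no transverse derivatives, and so it is invariant under rotations of $z_i$. Thus $v_i$ is a rotation-invariant function plus a $C^1$ function. For a rotation-invariant function, $|\partial|=|\bar\partial|$. Hence $v_i\in H^1$. Since $Y$ has zero capacity, it is removable.\qed

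\subsection{The limit of the necks}
Put
\[L=\log(1/\ee),\qquad\kappa=\ee/\sqrt L,\qquad\gamma_0=2/(m+4).\]
Constants in exponents will depend only on the dimensions, and $\tau$ is small compared with them.

Choose $\ep(y)$ measurably, and let $\rho_*=\ee^{1/2}+r_0+|\ep|^{1/2}$. Suppose $\rho_*(y)\ge l\ge C\ee^{1/2}$. Then there is $r\gtrsim l$ with $\int_{T\cap B_r(y,0)}(\DD+u^2)\gtrsim l^4r^m$. If $r_0\gtrsim l$, this follows from the definition of $r_0$. Otherwise it follows from the lower density bound at the waist of a neck.

Let $\rho$ be the least $\ee^{3\tau}$-Lipschitz function with $\rho\ge\ee^{-\tau}\rho_*$. The preceding observation and Vitali's covering lemma, applied for dyadic values of $l$, give
\begin{equation}\label{eqrho}
\rho\ls\ee^{\gamma_0-\tau},\qquad|\{\rho\ge l\}|\ls\ee^{2-C\tau}l^{-4}.
\end{equation}

For $r\ge\rho(y)$ the sheets have slope $o(1)$. If $i$ is an index of $\alpha$, let $D^i_\alpha(y,r)$ be the mean of $f_\alpha$ over the circle $|z_i|=r$ in the $i$-th sheet of $T_y$. Proposition \ref{propneck} and Bessel's inequality give
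\begin{equation}\label{eqD}
|D_\alpha^i-\ep_\alpha|\ls\fm r^{1-\tau},\qquad\frac{2\pi}r\sum_{\alpha\ni i}|\nabla_yD_\alpha^i|^2\le\oint_{|z_i|=r}|\nabla_yu_i|^2.
\end{equation}
The second inequality also holds without the derivatives. Using the first index $i$ of $\alpha$, define
\[\hat\ep_\alpha=\frac1{\tau L}\int_\rho^{\rho\ee^{-\tau}}D_\alpha^i\,\frac{dr}r,\qquad\fn=\fm\rho\,\ee^{-2\tau}.\]
Then $|\hat\ep-\ep|\ls\fn$. By \eqref{eqm}, \eqref{eqrho} and H\"older's inequality,
\begin{equation}\label{eqn}
\|\fn\|_{L^2}\ls\ee^{1+\gamma_0/2},\qquad\int\fn^{3/2}\ls\ee^{-3\tau}\Big(\int\fm^2\Big)^{3/4}\Big(\int\rho^6\Big)^{1/4}=o(\ee^2).
\end{equation}

When we differentiate $\hat\ep$, the term containing $\nabla\rho$ is $O(\ee^\tau\fm)$. So \eqref{eqD} and the Cauchy--Schwarz inequality give $\|\hat\ep\|_{H^1}\ls\kappa$. Hence
\[\hat\ep/\kappa\to\phi\ \text{ weakly in }H^1(B_2^m),\qquad\ep/\kappa\to\phi\ \text{ in }L^2,\]
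and $\phi$ takes values in $\XX$. The map $\phi$ does not depend on $\tau$, because by \eqref{eqD} it is also the $L^2$ limit of $D(\cdot,1/L)/\kappa$.

Proposition \ref{propneck} and \eqref{eqtube} also give, over $B_1^m$,
\begin{equation}\label{eqconc}
\int_{T\cap\{|x|\le R\}}u^2\ls\ee^2\Big(\int_{B_1^m}|\phi|^2+R+o(1)\Big),
\end{equation}
and, over $B_2^m$,
\begin{equation}\label{eqtsmall}
\int_{T\cap\{|x|\le1\}}t^2\ls\int(|\ep|+r_0^2)\,dy+\ee^2=o(\ee).
\end{equation}

\begin{lem}\label{lemlower}
For every ball $B\subset B_1^m$ and every $R>0$,
\[\liminf\ee^{-2}\int_{T\cap(B\times\{|x|<R\})}\DD\ge\pi\int_B|\nabla\phi|^2.\]
\end{lem}
\begin{proof}
Let $\chi$ be a cutoff that is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let $r\in[\ee^{1/2-C\tau},\ee^\tau]$, where $C$ is so large that $|\{\rho\ge r/2\}|\to0$. Put $\chi_r=\chi(2\rho/r)$.

We claim that $\kappa^{-1}\chi_r\nabla_yD^i_\alpha(\cdot,r)\to\nabla\phi_\alpha$ as distributions, uniformly in $r$. First, $\kappa^{-1}\chi_r\nabla\hat\ep\to\nabla\phi$. Integrate the difference by parts. We have $\|\chi_r(D-\hat\ep)\|_{L^2}=o(\kappa)$ and $|D-\hat\ep||\nabla\chi_r|\ls\ee^\tau\fm$. This proves the claim.

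The sum $\sum J_i$ is at most the Jacobian of the projection to $Y$. So $\DD\ge(\frac12-o(1))|\nabla_yu_i|^2$ on $\{|z_i|\ge\rho\}$. Now use \eqref{eqD} and lower semicontinuity, and integrate in $dr/r$ over a range of length $(\frac12-C\tau)L$. Each $\alpha$ is counted on two sheets. We get the lemma with an extra factor $1-C\tau$. Let $\tau\to0$.
\end{proof}

\subsection{The limit minimizes energy}
\begin{lem}\label{lemmin}
The map $\phi$ minimizes the Dirichlet energy among $\XX$-valued maps on every ball compactly contained in $B_1^m$.
\end{lem}
\begin{proof}
We replace part of $T$ by a family of exact necks. The replacement is made abruptly: at distance $|x|$ from the axis, the transition has width comparable to $|x|$. This gains a factor $|x|$ in its cost.

\emph{Step 1. The family of necks.}
Let $\phi'$ be a competitor that differs from $\phi$ on a compact subset of a ball. To lighten notation we center the ball at $0$. Fix $\eta>0$. By the pigeonhole principle there is an annulus $\{a<|y|<a+2h\}$ in the ball, surrounding that subset, on which $\hat\ep/\kappa$ has energy at most $\eta$ along a subsequence. By Lipschitz truncation followed by $\mathcal P$, there is a Lipschitz map $\phi''$ into $\XX$ with $\|\phi''-\phi'\|_{H^1}^2\le\eta h^2$.

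Interpolate by a cutoff between $\kappa\phi''$ on $B_a^m$ and $\hat\ep$ outside $B^m_{a+h}$, and apply $\mathcal P$. Then replace each component $\lambda_\alpha$ by $\lambda_\alpha\min(1,|\lambda_\alpha|\ee^{-10})$. We get a Lipschitz map $\lambda$ into $\XX$ with $\|\lambda\|_{H^1}\ls\kappa$ and $\sup|\lambda|\to0$. It satisfies $|\lambda-\ep|\ls\fn$ outside $B^m_{a+h}$, and
\begin{equation}\label{eqlam}
\limsup\ee^{-2}\int_{B^m_{a+2h}}\sum_\alpha|\nabla\lambda_\alpha|^2\log\frac1{|\lambda_\alpha|}\le\int_{B_a^m}|\nabla\phi''|^2+C\eta.
\end{equation}

Let $N_\lambda=\{(y,x):x\in N_{\lambda(y)}\}$. Away from $Y$ it is a Lipschitz submanifold. For fixed $n$ we have $|\nabla\lambda_\alpha|\le C_n|\lambda_\alpha|^{1/2}$, so its mass in $\{|x|\le r\}$ is $O(r^2)$. Hence $N_\lambda$ is a cycle.

The normal velocity of its slices has rank at most $2$ and norm $|\nabla\lambda_\alpha|/|x|$. So its area element is at most $1+\frac12|\nabla\lambda_\alpha|^2/|x|^2$ times the area element of the slice multiplied by $dy$. The part of a neck in $\{|z_i|,|z_j|<r\}$ has area at most $2\pi r^2$, and on it $\int|x|^{-2}=2\pi\log(r^2/|\lambda_\alpha|)$.

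For $b\in(a+h,a+2h)$, put $B=B_b^m$ and $U_r=B\times\{\max_i|z_i|<r\}$. Fix a small $R$. Then
\begin{equation}\label{eqneck}
\ms(N_\lambda\rest U_{R^2})\le\ms(\CC\rest U_{R^2})+\pi\int_B\sum_\alpha|\nabla\lambda_\alpha|^2\log\frac1{|\lambda_\alpha|}.
\end{equation}

\emph{Step 2. The competitor.}
The nearest point projection $\Pi_\lambda$ onto $N_\lambda$, for a fixed $\lambda\in\XX$, is smooth on $\{\dist(x,N_\lambda)<2c_0|x|\}$. Here $c_0$ is a small dimensional constant. Put
\[V_\lambda(x)=\chi\Big(\frac{\dist(x,N_\lambda)}{c_0|x|/2}\Big)(x-\Pi_\lambda x).\]
Then $|\partial_xV|\ls1$ and $|\partial_\lambda V|\ls1/|x|$. At a given point, $V$ involves only one component of $N_\lambda$.

Let $\varphi_R(|x|)$ be a logarithmic cutoff that is $1$ for $|x|\le2R^2$ and $0$ for $|x|\ge R$. Define
\[\varphi=\chi\Big(\frac{\dist(y,B)}{|x|}\Big)\Big(1-\chi\Big(\frac{|x|}{\Lambda r_0}\Big)\Big)\varphi_R,\qquad F(y,x)=\big(y,\ x-\varphi V_{\lambda(y)}(x)\big).\]
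Note that $|\nabla\varphi|\ls1/|x|$, and that $F$ moves only points where Proposition \ref{propneck} applies. Let
\[S_0=(F_\#T)\rest U_{R^2}^c+N_\lambda\rest U_{R^2},\qquad\Xi=\partial S_0.\]
The two pieces agree along the side of $U_{R^2}$. Over $\partial B$ they agree where $|x|\ge r_1:=C(r_0+\sqrt\fn)$, since there $T_y$ is a small graph over $N_{\lambda(y)}$. So $\Xi$ lies over $\partial B$, in $\{|x|\le r_1\}$. The homotopy $(y,x)\mapsto(y,sx)$ fills $\Xi$ with mass at most $\int_\Xi|x|$. Let $S$ be $S_0$ plus this filling. It is a competitor for $T$.

\emph{Step 3. The cost of the transition.}
Over the complement of $B$, put $\varpi=\fm|x|^{-1-\tau}+\fn|x|^{-2}$. We claim that the Jacobian of $F$ along $T$ is at most $1+C\mathcal J$, where
\[\mathcal J=\min(1,\varpi^2)+|\nabla\lambda|^2/|x|^2.\]
If $|x|\ge r_1$, then $T_y$ and its image are both normal graphs of scale-invariant $C^1$ size $O(\varpi)$ over the minimal surface $N_{\lambda(y)}$. So their area elements agree up to $O(\varpi^2)$. The normal velocity of the image is $O(\varpi)$ plus a term of rank at most $2$ and size $O(|\nabla\lambda|/|x|)$. If $|x|\le r_1$, then $\varpi\gtrsim1$, and $DF$ is a bounded map plus such a term. This proves the claim.

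A point outside $B$ is moved only for those $b$ in an interval of length $2|x|$. So the average over $b$ of the increase of mass outside $B$ is at most
\[\frac Ch\int_{T\cap\{\Lambda r_0\le|x|\le R\}}|x|\mathcal J\ls\frac1h\int\big(R^{1-2\tau}\fm^2+\fn^{3/2}+R|\nabla\lambda|^2\big)dy.\]
By \eqref{eqtube} and the coarea formula, the average of $\int_\Xi|x|$ is at most
\[\frac Ch\Big(\int r_1^3\,dy+\ee^2\sup r_1\Big).\]
This is $o(\ee^2)$ by \eqref{eqm} and \eqref{eqn}. We can therefore choose $b=b_n$ so that both costs together are at most $Ch^{-1}R^{1/2}\ee^2+o(\ee^2)$.

In $U_R\setminus U_{R^2}$, the current $S$ consists of graphs of the functions $(1-\varphi_R)\ee v_i$, up to errors $o(\ee)$ in $H^1$. The $v_i$ are $C^1$ across $Y$ by Proposition \ref{propblow}(a). So the mass of $S$ there exceeds that of $\CC$ by at most $C\ee^2/|\log R|+o(\ee^2)$.

\emph{Step 4. Comparison of Euclidean masses.}
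In each slice of $T\cap U_R$, the boundary circles of the sheets $j\ne i$ project under $\pi_i$ to curves of length $O(R\ee)$. So $\pi_i$ covers the disc of radius $R$ up to an area $O(R^2\ee^2)$. Hence
\[\ms(T\rest U_R)\ge\ms(\CC\rest U_R)+\int_{T\cap U_R}\DD-CR^2\ee^2.\]
Combine this with Lemma \ref{lemlower}, \eqref{eqlam}, \eqref{eqneck} and Step 3. Writing $o_R(1)$ for a quantity that tends to zero with $R$, we get
\begin{equation}\label{eqcomp}
\limsup\frac{\ms(S)-\ms(T)}{\ee^2}\le\pi\int_{B^m_a}\big(|\nabla\phi''|^2-|\nabla\phi|^2\big)+C\eta+o_R(1).
\end{equation}

\emph{Step 5. Return to the metric $g$.}
We check that $E(S)\ls\ee^2$ and $\int_St^2=o(\ee)$, with constants that do not depend on $R$.
\begin{itemize}
\item The bound on $\mu_S$ follows from \eqref{eqcomp} and Step 2 of Lemma \ref{lemint}.
\item On $N_\lambda$, the integrals of $|x|^2t^2$ and of $t^2$ are bounded by $\int(L|\lambda|^2+|\nabla\lambda|^2)+\ee^2$ and by $\int|\lambda|+\ee^2$.
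\item On $F_\#T$ outside $B$, the product of $t^2$ and the Jacobian is $\ls t^2+\mathcal J$, evaluated on $T$. We have $\int|x|^2\mathcal J\ls\ee^2$ and $\int\mathcal J\ls\int r_1^2+\ee^2=o(\ee)$. Now use \eqref{eqtsmall}.
\item The remaining pieces were estimated in Step 3.
\end{itemize}

Apply Lemma \ref{lemint} to $S$ and to $T$, with $\Phi=\psi(\Phi_g-\Phi_{g_E})$, where $\psi$ is a cutoff equal to $1$ on $B_{3/2}$. This integrand is an admissible one of norm $O(\delta)$ plus one of norm $O(\fa)$. So the error terms are $o(\ee^2)$.

The linear terms cancel where $S=T$. Elsewhere $|h_i|\ls\fa$, and $\int_{\{|x|\le2R\}}|u_i|J_i\ls R\ee$ by \eqref{eqpt}. Therefore
\[0\le\ms_g(S)-\ms_g(T)\le\ms(S)-\ms(T)+CR\ee^2+o(\ee^2).\]
Use \eqref{eqcomp}, let $R\to0$, and then let $\eta\to0$.
\end{proof}

\subsection{Proof of (b)}
Let $y\in Z_\infty$. By \eqref{eqD} without derivatives, and by Proposition \ref{proptan}(a),
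\[\int_{B^m_r(y)}|\phi|^2\ls\limsup\ee^{-2}\int_{T\cap B_{2r}(y,0)}u^2\ls r^{m+2}.\]
By \eqref{eqconc}, the following lemma finishes the proof.
\begin{lem}
Let $\phi\not\equiv0$ be a locally energy-minimizing map from $B_1^m$ to $\XX$. Then the set of $y$ with $\int_{B_r(y)}|\phi|^2=O(r^{m+2})$ has dimension at most $m-1$.
\end{lem}
\begin{proof}
This is a standard argument; compare \cite{GS,CL}. Since $\XX$ is a cone, both variations of the domain and multiplication by scalar functions are allowed. They show that the frequency
\[\mathcal N(y,r)=r\int_{B_r(y)}|\nabla\phi|^2\Big/\int_{\partial B_r(y)}|\phi|^2\]
is non-decreasing in $r$, and that it is constant only if $\phi$ is homogeneous about $y$. In particular $\phi$ vanishes on no open set. Our set is contained in the closed set $\{\mathcal N(y,0+)\ge1\}$.

Interpolation followed by $\mathcal P$ shows that bounded sequences of minimizers subconverge strongly in $H^1_{loc}$ to minimizers. So Federer's dimension reduction \cite{Fe2} applies. Suppose the set had dimension greater than $m-1$. We would obtain a non-zero homogeneous minimizer that depends only on $y_1$ and has positive frequency at a point with $y_1\ne0$. It would then vanish on a half-space, which is impossible.
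\end{proof}

\section{Proof of Theorem \ref{thmup}}\label{secup}
\subsection{The sets to be removed}
Fix $Q$, a coordinate system on $M$, and a closed coordinate ball $\mathsf B$ whose double $2\mathsf B$ lies in the chart. Let $\eta_0$ be a small dimensional constant, and let $l$ be a large integer.
\begin{defn}
Let $T$ be $g$-minimizing in $2\mathsf B$, with mass at most $l$. The set $\ZZ_l(g,T)$ consists of the points $p\in\mathsf B$ for which there is a linear map $\mathsf L$ with $|\mathsf L-I|\le\eta_0$ and $\mathsf L^*g(p)=g_E$, such that the following holds. In the coordinates $q\mapsto p+r\mathsf Lq$,
\[\Big|\int_T\varphi-\int_{\CC}\varphi\Big|\le l\,r^{1/l}\|\varphi\|_{C^8}\qquad\text{for all }r\le1/l\text{ and }\varphi\in C_c^\infty(B_1).\]
\end{defn}
These sets are compact and increase with $l$. By Fact \ref{fctcpt}, limits of points of $\ZZ_l(g_n,T_n)$ lie in $\ZZ_l(\lim g_n,\lim T_n)$.

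\subsection{A rough metric}
Fix $m-1<s'<s<m$, an integer $k\ge20$, and a smooth metric $g^0$. Choose $\gamma\in(m-s',1)$ and put $\nu=k+\gamma$. For a large number $\Theta$, define
\[w_j=\Theta^{-j\nu}\operatorname{Re}\big(\exp(i\Theta^jy_1)\,dz_1\,dz_2\big),\qquad g=g^0+\sum_{j\ge j_0}w_j,\]
where the sum is cut off outside $2\mathsf B$. As $j_0\to\infty$, the metric $g$ converges to $g^0$ in $C^k$.

\begin{prop}\label{proprough}
For every $g$-minimizing $T$ as above, $\hm^s(\ZZ_l(g,T))=0$.
\end{prop}

The perturbation enters through the following lemma.
\begin{lem}\label{lemwave}
Let $\Theta$ be large in terms of $m,\gamma,s'$. Let $\lambda_j=\lambda_0\Theta^j$ with $\lambda_0>0$, and let $A_0$ be a complex-valued $C^{k+1}$ function on a ball in $\R^m$. For any phases $\varphi_j$, the zero set of
\[A=A_0+\sum_{j\ge0}\lambda_j^{-\nu}\exp(i\lambda_jy_1+i\varphi_j)\]
has dimension less than $s'$.
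\end{lem}
\begin{proof}
The zeros at which some derivative of order at most $k$ is non-zero lie in countably many $C^1$ hypersurfaces. The other zeros satisfy $\partial_1^kA=0$. Let $y,y'$ be two of them with $|y-y'|\le1/\lambda_j$, where $j$ is large. Comparing the $j$-th term of $\partial_1^kA$ with the rest gives
\[\tfrac12\lambda_j^{1-\gamma}|y_1-y_1'|\le\sum_{j'<j}\lambda_{j'}^{1-\gamma}|y_1-y_1'|+2\sum_{j'>j}\lambda_{j'}^{-\gamma}+C(A_0)\lambda_j^{-1}.\]
For large $\Theta$ and $j$, this implies $|y_1-y_1'|\le20\Theta^{-\gamma}/\lambda_j$. So a set of such zeros of diameter $1/\lambda_j$ splits into $C\Theta^{m-\gamma}$ sets of diameter $1/\lambda_{j+1}$. The dimension is therefore at most $m-\gamma+\log C/\log\Theta$.
\end{proof}

\subsection{Proof of Proposition \ref{proprough}}
Put $\beta=(s-s')/(d+2+\nu)$, and fix an integer $K>\nu+m/\beta$. Let $g^{(r)}$ be $g^0$ plus those $w_j$ with $\Theta^jr\le1$.

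For $p\in\ZZ_l$, a \emph{$\delta$-chart} at $(p,r)$ is a map $\Psi(q)=p+rP(q)$ with $\|P-\mathsf L\|_{C^{K+20}(B_8)}\le\delta$, for some linear map $\mathsf L$ with $\mathsf L^*g(p)=g_E$. Define
\[\ee(p,r)=r^\nu+\inf_\Psi\Big(\|u\|_{L^2(\Psi^{-1}T\cap B_8)}+\big\|\fd(r^{-2}\Psi^*g^{(r)})\big\|_{C^{K+12}}\Big),\]
where the infimum is over all $\delta$-charts. The affine chart shows that $\ee(p,r)\to0$ as $r\to0$, uniformly on $\ZZ_l$. The waves omitted from $g^{(r)}$ have rescaled $C^{14}$ norm $O(r^\nu)$. So for small $\delta$ and $r$, Assumption \ref{ass} holds in a nearly optimal chart, with excess $C\ee(p,r)$.

Give the ball $B_{r/4}(p)$ the weight
\[\mathbf w(p,r)=r^s\big(\ee(p,r)/r^\nu\big)^\beta\ge r^s.\]
The proposition follows by iterating the next lemma.
\begin{lem}
There is $\delta>0$ such that, for all small $r$ and all $p\in\ZZ_l$, the set $\ZZ_l\cap B_{r/4}(p)$ is covered by balls $B_{r_i/4}(p_i)$ with $p_i\in\ZZ_l$, $r_i\le r/2$ and $\sum\mathbf w(p_i,r_i)\le\frac12\mathbf w(p,r)$.
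\end{lem}
\begin{proof}
Suppose not. Take $\delta_n\to0$ and counterexamples $(p_n,r_n)$, with $r_n$ so small that $r_n+\ee_n\le\delta_n^4$, where $\ee_n=\ee(p_n,r_n)$. Work in nearly optimal charts $\Psi_n$. The set to be covered is then contained in the set $Z_n$ of Section \ref{sectan}.

\emph{Step 1. Any smaller ball.}
Let $p'\in\ZZ_l$ correspond to $q'\in Z_n$, and let $\theta\le\theta_0$, a small constant. If $\theta\ge\ee^{1/2}$, consider the map $q\mapsto\Psi((y(q'),0)+\theta\mathsf Dq)$. Here $\mathsf D$ is block diagonal and scalar in $x$, and it makes the normal part of the metric Euclidean at the center. Since $|x(q')|\ls\ee$, this map is a $\delta$-chart at $(p',\theta r)$. The newly included waves contribute $O(r^\nu)$ to the defect. Hence
\[\ee(p',\theta r)\ls\theta^{-d-2}\ee.\]
For $\theta<\ee^{1/2}$ this bound is trivial. By the choice of $\beta$,
\begin{equation}\label{eqthin}
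\mathbf w(p',\theta r)\ls\theta^{s'}\mathbf w(p,r).
\end{equation}
So there is $\eta>0$ such that any subset of $\ZZ_l\cap B_{r/4}(p)$ with $\hm^{s'}_\infty\le\eta$ in the chart can be covered with total weight at most $\frac18\mathbf w(p,r)$.

Apply Proposition \ref{proptan}(b) with $s'$ and this $\eta$. This disposes of $Z_n\setminus Z'_n$. Let $Z'_\infty$ be the limit of the sets $Z_n'$. If $\hm^{s'}(Z'_\infty)=0$, then for large $n$ the set $Z_n'$ also has content at most $\eta$, and we have a contradiction. So we assume that $\hm^{s'}(Z'_\infty)>0$.

\emph{Step 2. Constraints on the limit.}
Let $v_i$ be as in Proposition \ref{propblow}, normalized by $\ee_n$. Let $\gamma_{ij}$ be the limit of $g_{z_iz_j}|_Y/\ee$. For $a\in\C_i$ and $b\in\C_j$, where $1\le i<j$, define on $Y$
\[A_{ij}(a,b)=\gamma_{ij}(a,b)+b\cdot\partial_av_i+a\cdot\partial_bv_j.\]
Let $\mathsf b(y)$ be the vector $(v_i(y,0))_i$ modulo the subspace $\{(u_i(0,x))_i:x\in\R^{c+2}\}$.

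We claim that $A_{ij}$ and $\mathsf b$ vanish on $Z_\infty'$. Let $q_n\in Z'_n$ converge to $(y,0)$. Proposition \ref{proptan}(a) shows that $v_i(y,0)=\lim u_i(q_n)/\ee_n$, so $\mathsf b(y)=0$.

The planes of the tangent cone at $q_n$ are graphs of linear maps of size $O(\ee)$. Divide the inequality in Proposition \ref{proptan}(b) by $\ee$, with $\varphi$ supported away from $Y$. Let $n\to\infty$, and then let the scale tend to zero. We find that these linear maps, divided by $\ee$, converge to $Dv_i(y,0)$. The planes are orthogonal in the metric at $q_n$, and the linearization of this condition is $A_{ij}(y)=0$.

\emph{Step 3. The waves are negligible.}
Suppose that $r_n^\nu/\ee_n$ has a positive limit. The linear parts of the charts converge to a map $\mathsf L$, and $\mathsf L\CC$ is the limit of the tangent cones at the $p_n$. After composing with a symmetry of $\CC$, we may assume that $|\mathsf L-I|\le\eta_0$.

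The omitted waves, divided by $\ee$, converge in $C^{14}$ to a positive multiple of
\[\operatorname{Re}\sum_{j\ge0}\lambda_j^{-\nu}\exp(i\lambda_j\xi\cdot q+i\varphi_j)\,\mathbf h,\qquad\xi=\mathsf L^Te_1,\quad\mathbf h=\mathsf L^*(dz_1\,dz_2),\]
with $\lambda_j=\lambda_0\Theta^j$. The rest of the limiting defect is $C^{K+11}$.

For a single wave, the equation $\Delta v_i=-H_i^\infty$ has a plane wave solution. Its contribution to $A_{12}$ is $\lambda_j^{-\nu}\operatorname{Re}(\mathbf a\exp(i\lambda_j\xi\cdot y+i\varphi_j))$, where by homogeneity $\mathbf a$ does not depend on $j$. When $\mathsf L=I$, the wave does not change the mean curvatures to first order, and $\mathbf a=dz_1\,dz_2$. So for small $\eta_0$ the real linear map $\zeta\mapsto\operatorname{Re}(\mathbf a\zeta)$ is injective.

Apply a left inverse of this map to $A_{12}$, and rotate $Y$. We obtain a multiple of a function of the form in Lemma \ref{lemwave}. By Step 2 this gives $\hm^{s'}(Z'_\infty)=0$, a contradiction.

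Thus $r_n^\nu=o(\ee_n)$. The limiting defect $\fd_\infty$ and the functions $v_i$ are then of class $C^{K+11}$.

\emph{Step 4. Improving the chart.}
Let $Z''$ be the compact subset of $Z'_\infty$ where all $A_{ij}$ and $\mathsf b$ vanish to order $K+6$. The rest of $Z'_\infty$ lies in countably many hypersurfaces of $Y$. Below, $C_*$ denotes constants that depend on the limit.

Let $\fd'$ be the linearization of $\fd$ at $g_E$. For each $y_0\in Z''$ we construct a polynomial vector field $X$, with coefficients bounded by $C_*$, such that
\begin{equation}\label{eqX}
\big|u_i(X)-v_i\big|+\big|\fd_\infty+\fd'(\Lie_Xg_E)\big|\le C_*|q-(y_0,0)|^{K+1},
\end{equation}
where the first term is evaluated on $P_i$. We compute with Taylor polynomials at $y_0$.

Since $\mathsf b$ vanishes to high order, there is $x_0(y)$ with $u_i(0,x_0(y))=v_i(y,0)$ to that order. Start with
\[X=(0,x_0(y))+\sum_i\big(v_i(y,z_i)-v_i(y,0)\big).\]
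Its normal part on $P_i$ is $v_i$. So it cancels the mean curvatures, and it turns $\gamma_{ij}$ into $A_{ij}$, which vanishes to high order. We now add three fields tangent to all the $P_i$. They do not affect these properties.
\begin{itemize}
\item A field $(B(y)x,0)$ cancels the block $g_{xy}$.
\item A field $(0,B'(y)x)$, with $B'\C_i\subset\C_i$, cancels the remaining blocks of $g_{xx}$.
\item A field $(0,B''_y(x,x))$, containing only products of coordinates from different blocks, cancels the $\partial_xg_{z_iz_j}$. Indeed it changes $\partial_eg(a,b)$ by $2a\cdot B''(b,e)+2b\cdot B''(a,e)$. If $e$ is in the block of $a$, only the first term is present, and we solve for it. If $a,b,e$ lie in three different blocks, we solve by Christoffel's formula.
\end{itemize}
This proves \eqref{eqX}.

Repeat Step 1 with $\Psi\circ(\mathrm{id}+\ee X)$ in place of $\Psi$, for a fixed small $\theta$ and for $q'$ within $\theta$ of $(y_0,0)$. Away from $Y$, the new graph functions divided by $\ee$ converge to $v_i-u_i(X)$. By Proposition \ref{propblow}(b), a thin tube about $Y$ contributes a negligible amount to $\|u\|_{L^2}$. The new defect divided by $\ee$ is bounded in $C^{K+12}$, and it converges to the expression in \eqref{eqX}. Hence, for large $n$,
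\[\ee(p',\theta r)\le C_*\theta^K\ee.\]

Cover $Z''$ by $C\theta^{-m}$ open balls of radius $\theta/16$. The part of $\ZZ_l$ in them can then be covered with total weight at most
\[C_*\theta^{s-m+\beta(K-\nu)}\mathbf w(p,r)\le C_*\theta^s\,\mathbf w(p,r).\]
For small $\theta$ this is at most $\frac18\mathbf w(p,r)$. The part of $Z'_\infty$ outside these balls is compact and $\hm^{s'}$-null. So for large $n$ the corresponding part of $Z'_n$ is covered by Step 1. The total weight is at most $\frac38\mathbf w(p,r)$, a contradiction.
\end{proof}

\subsection{Wrapping up}
Let $\mathcal S$ be the set of smooth metrics $g$ for which some $T$ has $\hm^s_\infty(\ZZ_l(g,T))\ge1/l$. Hausdorff content is upper semicontinuous on compact sets. So, by Fact \ref{fctcpt}, this condition passes to $C^k$ limits of metrics. In particular $\mathcal S$ is closed.

Suppose that $\mathcal S$ has an interior point $g^0$. Then for some $k\ge20$ it contains all smooth metrics in a $C^k$ ball about $g^0$. For large $j_0$ it contains all partial sums of the rough metric. The condition passes to their limit, which contradicts Proposition \ref{proprough}. So $\mathcal S$ is nowhere dense.

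Remove these sets for all $Q$ and $l$, all rational $s\in(m-1,m)$, all rational balls, and all charts obtained from a finite atlas by rational linear maps. A residual set of metrics remains. Let $g$ belong to it, and let $T$ be locally minimizing. Then all the sets $\ZZ_l(g,T)$ are $\hm^s$-null.

If $T$ has a tangent cone congruent to $\CC$ at some point, then Assumption \ref{ass} holds in a small rescaled ball about that point. By Proposition \ref{proptan}(b) with $\eta\to0$, $\hm^s$-almost every such point lies in one of the sets $\ZZ_l(g,T)$. Fact \ref{fctcone} now gives $\hm^s(\sing T)=0$ for every $s>d-3$.\qed

\section{Proof of Theorem \ref{thmlow}}\label{seclow}
\subsection{Preparing a representative}
Triangulate $M$ smoothly. Choose a simplicial cycle $W_0\in[\Sigma]$ with the fewest simplices, and let $\Delta$ be one of them. No non-zero subcycle of $W_0$ is null-homologous, since otherwise we could remove it. By linear algebra, there is a cocycle that is $1$ on $\Delta$ and $0$ on the other simplices of $W_0$. Its dual $c$-cycle $W^*$ meets $W_0$ only at the barycenter of $\Delta$, and $W^*\cdot[\Sigma]=1$.

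Embed $\rpt\subset S^4\subset S^{c+2}$. Following \cite{L1}, consider the cycle
\[\big(\operatorname{Cone}(\rpt)\times\R^{d-2}\big)\cap S^{d+c}.\]
Its regular part is connected. In a neighborhood $\mathcal V\cong B^{c+3}\times S^{d-3}$ of its singular set, it equals $\operatorname{Cone}(\rpt)\times S^{d-3}$. Place this cycle in a small ball near $\Delta$, away from $W_0$ and $W^*$, and join it to $\Delta$ by a tube. We obtain a cycle $W\in[\Sigma]$.

In a collar $\partial\mathcal V\times[-1,1]$ we have $W=\Gamma\times[-1,1]$, where $\Gamma=\rpt\times S^{d-3}$. The collar and the barycenter of $\Delta$ lie in a single connected smooth part of $W$. By the constancy theorem, a cycle in $[\Sigma]$ supported in a small neighborhood $U$ of $W$ projects to this part with constant multiplicity. That multiplicity is $W^*\cdot[\Sigma]=1$.

\subsection{The metric}
Let $\pi$ be the projection of a tubular neighborhood of $\Gamma$ in $\partial\mathcal V$ onto $\Gamma$. Choose a metric on $\partial\mathcal V$ that makes $\pi$ a Riemannian submersion, and multiply it by $1+\dist(\cdot,\Gamma)^2$ near $\Gamma$. Extend it to a metric on $M$ that is a product on the collar. Let $g_\ell$ be obtained by stretching the collar to $\partial\mathcal V\times[-\ell,\ell]$.

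Take $U$ to be a product along the collar and to lie in the domain of $\pi$ there. Choose $\varrho\in C_c^\infty(U,[0,1])$, equal to $1$ near $W$ and constant in the collar direction. Put
\[h_\ell=\big(\varepsilon+(1-\varepsilon)\varrho\big)^{-2}g_\ell.\]
These metrics have bounded geometry, uniformly in $\ell$ and $\varepsilon$. The mass of $W$ is $2\ell|\Gamma|+O(1)$. By monotonicity, a minimizer that leaves $U$ has mass $\gtrsim\varepsilon^{-d}$. So we can choose $\varepsilon=\varepsilon(\ell)$ such that all minimizers in $[\Sigma]$ lie in $U$, for all metrics within $1/\ell$ of $h_\ell$ in $C^3(h_\ell)$. We show that for large $\ell$ this open set of metrics can serve as $\Omega_{[\Sigma]}$.

\subsection{The singular set}
Let $T$ be a minimizer for such a metric. Its $h_\ell$-mass is at most $2\ell|\Gamma|+C$. In the collar it projects onto $\Gamma\times[-\ell,\ell]$. The Jacobian $J$ of this projection satisfies $1-J\gtrsim\dist(\cdot,\Gamma)^2$. So $\int_T(1-J)\le C$ over the collar.

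On some segment of the collar of length $10$, this integral is therefore $O(1/\ell)$, and the mass of $T$ there is bounded. By the lower density bound, the support of $T$ in the middle of the segment converges to the cylinder over $\Gamma$ as $\ell\to\infty$. By Fact \ref{fctcpt}, for large $\ell$ the current $T$ is there a single smooth graph over the cylinder, with small $C^1$ norm.

Cut $T$ along a cross-section of this segment, and let $T'$ be the part on the side of $\mathcal V$. Its boundary fibers over $S^{d-3}$, with fiber $\rpt$. Suppose that the projection of $\sing T'$ to $S^{d-3}$ missed a point. It would then miss an open set. By Sard's theorem, some fiber of $T'$ would be a compact $3$-manifold with boundary $\rpt$. This is impossible, because $\rpt$ has odd Euler characteristic. So $\sing T'$ projects onto $S^{d-3}$, and $\hm^{d-3}(\sing T)>0$.\qed

\section{Discussions}\label{secdis}
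\subsection{Finer structure}
Theorem \ref{thmup} concerns Hausdorff dimension only. We have not shown that the generic singular set is $(d-3)$-rectifiable or has finite measure. In particular, for $d=3$ we obtain dimension zero but not finiteness.

\subsection{Integral currents}
Mod $2$ coefficients are used in two essential ways. Regular points have multiplicity one, and the two-dimensional minimizing cones are unions of orthogonal planes. Both statements fail for integral currents, and the generic dimension of their singular sets, conjectured in \cite{L2}, is not addressed here.

\end{document}
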